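# Mirror symmetry for coloured HOMFLY–PT homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gukov–Stošić mirror symmetry between $S^r$-coloured and $\Lambda^r$-coloured triply graded homology for all links. We also prove a version for Young tableaux of arbitrary shape. Both follow from a monoidal autoequivalence of a completed, $y$-ified Hecke category that fixes all braids and exchanges $q$ and $t$.

## 1. Introduction

Transposing all colours of a link inverts $q$ in its coloured HOMFLY–PT polynomial. Gukov and Stošić [GS] conjectured that this symmetry lifts to coloured homology; see also [GGS]. In the gradings $a,q,t$ of §2, it should exchange $q$ and $t$. We write $V^\dagger$ for $V$ with these two gradings exchanged.

Conners [C1] gave a $y$-ified form of the conjecture: the categorified Young idempotents should admit $y$-ifications, and these should define mirror-symmetric link homologies.

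**Previous results.** The uncoloured case, conjectured in [DGR], was proved by Oblomkov–Rozansky [OR] and by Gorsky–Hogancamp–Mellit [GHM]. For nontrivial colours, the best result I know is due to Conners [C1]. He proved row–column symmetry for positive torus knots, and for positive torus links with one nontrivially coloured component, by computing both sides with the help of [HMe]. His papers [C2, C3] connect these computations to Webster–Williamson homology. As far as I know, $y$-ified idempotents were available only for rows and columns.

**Results.** Label each component of an oriented link $L$ by a positive integer $r$. Consider the two standard theories, each reduced by killing the polynomial generators of its unknot algebra at one point on each component.

* $H_\Lambda(L)$ is the homology of the complex of [MSV, WW], defined by singular Soergel bimodules, tensored with the Koszul complex of the elementary symmetric polynomials $e_1,\dots,e_r$.
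* $H_S(L)$ is the homology of the cable of $L$ with $Q_r=\bigotimes_{k=1}^r\operatorname{Cone}(u_k)$ inserted. Here $u_1,\dots,u_r$ generate the endomorphisms of Hogancamp's symmetrizer $P_r$ [H].

**Theorem 1.** For every labelled link, $H_\Lambda(L)\cong H_S(L)^\dagger$ up to an overall grading shift.

For a standard tableau $T$, let $P_T$ be the Elias–Hogancamp idempotent, $P_T^\vee$ its dual, and $T^t$ the transposed tableau.

**Theorem 2.**

(a) For every $T$ there are idempotent $y$-ifications $\mathbf P_T^-$ of $P_T$ and $\mathbf P_T^+$ of $P_T^\vee$.

(b) Inserting them into cables gives link invariants, up to overall shift, and
$$HY(L;\mathbf P_{T_1}^{\epsilon_1},\dots,\mathbf P_{T_p}^{\epsilon_p})^\dagger\cong HY(L;\mathbf P_{T_1^t}^{-\epsilon_1},\dots,\mathbf P_{T_p^t}^{-\epsilon_p}).$$
The graded pieces are finite-dimensional when the signs $\epsilon_i$ agree, in particular for knots.

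(c) Bounded versions of the $P_T$ give finite-dimensional link invariants $\overline H(L;T_1,\dots,T_p)$, up to overall shift. They categorify the coloured HOMFLY–PT polynomial up to a nonzero factor depending only on the tableaux, and
$$\overline H(L;T_1,\dots,T_p)^\dagger\cong\overline H(L;T_1^t,\dots,T_p^t).$$

Conners uses $P_T$ for rows and $P_T^\vee$ for columns. So (b) proves his conjecture for all links coloured by rows and columns. For other shapes we use the primitive idempotents $P_T$. We do not treat the central idempotents $P_\lambda$, or the conjectural fourth grading of [GGS].

Let $\mathcal D_n$ be the category generated by $y$-ified Rouquier complexes on $n$ strands under shifts, cones and direct sums.

**Theorem 3.** There is an exact monoidal autoequivalence $\Phi$ of $\mathcal D_n$, exchanging the shifts $q$ and $t$, such that:

1. $\Phi(\beta)\simeq\beta$ for every braid $\beta$;
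2. $\Phi$ acts on $\operatorname{End}(\mathbb 1)=\mathbb C[x,y]$ by $x_i\mapsto y_i$, $y_i\mapsto -x_i$;
3. $HY(\Phi X)\cong HY(X)^\dagger$ for every $X$.

**Method.** Our colours live in a completion of the uncoloured category under cones and direct sums. Completion is functorial, so a monoidal symmetry of the uncoloured category acts on colours.

We build such a symmetry by lifting the $\mathfrak{sl}_2$-action of [GHM] from homology to a dg category. We then compute its effect on idempotents. For Theorem 1, the mirror of the row colour turns out to be built from the bimodule $R\otimes_{R^{S_r}}R$, whose splitting gives the singular theory, as in Recio [R], who shows that singular Soergel bimodules arise by splitting 2-categorical idempotents in ordinary ones. That link homology symmetry should come from a monoidal Koszul duality was proposed by Hogancamp–Makisumi [HMa], who treat $GL_2$.

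## 2. Conventions and quoted results

### Gradings

We work over $\mathbb C$, with $R=\mathbb C[x_1,\dots,x_n]$. On a bimodule, $x_i$ and $x_i'$ denote the left and right actions.

There is a polynomial degree $h\in\frac12\mathbb Z$, with $h(x_i)=1$, and a cohomological degree $c$, which governs signs. We record them by the monomial $q^{h+c/2}t^{c/2}$, and put $\ell=h+c$. Thus $\deg x_i=q$, and differentials have degree $(qt)^{1/2}$. New variables $y_i$ have degree $t$.

When $h$ is integral, $\dagger$ preserves parity and the degree of the differential. It is then a symmetric monoidal operation on complexes.

### $y$-complexes

Following [GH], a *$y$-complex* with permutation $w$ is a direct sum $M$ of shifted Soergel bimodules, with a $\mathbb C[y]$-linear bimodule endomorphism $D$ of $M[y]$, of degree $(qt)^{1/2}$, such that
$$D^2=\sum_i y_i\,(x_i-x'_{w^{-1}(i)}).$$
Morphisms between $y$-complexes with the same permutation form a complex. There are no nonzero morphisms between different permutations. In $X\otimes X'$, the variable $y_j$ of $X'$ is identified with $y_{w(j)}$ of $X$. Setting $y=0$ is a monoidal functor $\rho$, and $X$ is a *$y$-ification* of any complex homotopy equivalent to $\rho X$.

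Let $b_i=R\otimes_{R^{s_i}}R$. Let $m:b_i\to R$ be multiplication, and let $\Delta:R\to b_i$ send $1$ to $x_i-x'_{i+1}$. The crossings are as follows.

* $\sigma_i$ has $b_i$ generated in degree $(h,c)=(-\frac12,0)$ and $R$ in degree $(-\frac12,1)$, with $D=m+(y_i-y_{i+1})\Delta$.
* $\sigma_i^{-1}$ has $R$ in degree $(\frac12,-1)$ and $b_i$ in degree $(-\frac12,0)$, with $D=\Delta+(y_i-y_{i+1})m$.

A braid word denotes the corresponding tensor product. The category $\mathcal D_n$ is the smallest full subcategory of the homotopy category containing all braids and closed under cones, arbitrary direct sums, and shifts with integral $h$.

Grade Hochschild cohomology so that $HH(R)=R\otimes\Lambda[\theta_1,\dots,\theta_n]$ with $\deg\theta_i=a$. If $w$ has $n-k$ cycles, set
$$CY(X)=t^{-k/2}\,HH(X)/(y_i-y_{w(i)})_i,\qquad HY(X)=H^*CY(X).$$

Write $FT_k$ for the full twist on the first $k$ strands. For a partition $\lambda$, put $\Sigma_\lambda=q^{n(\lambda)}t^{n(\lambda^t)}$, where $n(\lambda)=\sum(i-1)\lambda_i$.

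Call a graded space with an operator $F$ of degree $q/t$ *Lefschetz* if it is a direct sum of finite-dimensional $\mathfrak{sl}_2$-modules, each in a single $\ell$-degree and $a$-degree, with weight $h$ and raising operator $F$.

### Quoted results

**(F1)** [GH]. The crossings satisfy the braid group relations up to homotopy equivalence. We have $CY(X\otimes X')\simeq CY(X'\otimes X)$ and, up to shift, $CY((X\boxtimes\mathbb 1_1)\otimes\sigma_n^{\pm1})\simeq CY(X)$. These equivalences are local, hence natural in $X$.

As a $\mathbb C[x,y]$-module, $H^*\operatorname{Hom}(\mathbb 1,FT_k)$ is the ideal $J_k$ generated by alternating polynomials in the first $k$ pairs of variables. It surjects onto $H^*\operatorname{Hom}(R,\rho FT_k)$.

**(F2)** [GHM]. For every pure braid $\beta$, the space $HY(\beta)$ is Lefschetz for the operator (3) below, called $F_2$ in [GHM]. In our normalisation the centre of symmetry is $h=0$, as is forced by the symmetry of the HOMFLY–PT polynomial.

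**(F3)** [EH2]. For standard tableaux $T=(T^1\subset\dots\subset T^r)$ there are bounded above, mutually orthogonal idempotent complexes $P_T$ categorifying the Young idempotents $p_T$. The unit $R$ is equivalent to a finite one-sided twisted complex with one copy of each $P_T$.

For each $\lambda\vdash k$ there is a map $\Sigma_\lambda R\to\rho FT_k$ whose cone annihilates, on both sides, every $P_T$ with $T^k=\lambda$. The one-column idempotent is built from shifts of $B=R\otimes_{R^{S_r}}R$. The one-row idempotent is $P_r$.

**(F4)** [H]. We have $H^*\operatorname{Hom}(R,P_r)\cong H^*\operatorname{End}(P_r)=\mathbb C[u_1,\dots,u_r]$, where $\deg u_k=qt^{1-k}$ and $u_1=x_1$.

**(F5)** [WW, HRW]. Induction and restriction bimodules slide through coloured crossings ("fork-sliding"). Hochschild cohomology of singular Soergel bimodules is invariant under cyclic permutation of tensor factors. Both statements hold up to shift.

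### An elementary lemma

**Lemma 2.1.** Let $C$ be free over $\mathbb C[z_1,\dots,z_k]$. Suppose $C\otimes\Lambda[\eta_1,\dots,\eta_k]$ is a complex, finite-dimensional in each degree, with differential
$$D_0+\sum_j(z_j\partial_{\eta_j}+f_j\eta_j),$$
where $D_0$ and the $f_j$ are $\mathbb C[z]$-linear operators on $C$. Then the projection to $(C/(z),D_0)$ is a quasi-isomorphism.

*Proof.* Filter the kernel by total degree in $z$ and $\eta$. The associated graded differential is $D_0|_{z=0}+\sum z_j\partial_{\eta_j}$. The Koszul complex is contractible in each positive total degree, so the kernel is acyclic. ∎

## 3. The mirror functor

### 3.1. A strict model

The operator of [GHM] is not a strict derivation for tensor products of $y$-ified morphisms. We first pass to a model in which it is.

A *strict object* with permutation $w$ is a bounded below complex $(M,d)$ of Soergel bimodules with bimodule endomorphisms $\xi_1,\dots,\xi_n$ of degree $(q/t)^{1/2}$ and $\omega$ of degree $q/t$. These operators supercommute with one another and satisfy
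$$[d,\xi_i]=x_i-x'_{w^{-1}(i)},\qquad[d,\omega]=\sum_i(x_i+x'_{w^{-1}(i)})\,\xi_i.\tag{1}$$
On $M\otimes N$ put
$$\xi_i=\xi_i\otimes1+1\otimes\xi_{w^{-1}(i)},\qquad\omega=\omega\otimes1+1\otimes\omega+\sum_i\xi_i\otimes\xi_{w^{-1}(i)}.\tag{2}$$
This product is associative. It preserves (1) because, along each strand,
$$(x+x')\xi^M+(x'+x'')\xi^N+[d,\xi^M\xi^N]=(x+x'')(\xi^M+\xi^N).$$

The associated $y$-complex is $M^y=(M[y],d+\sum y_i\xi_i)$. By (1), its differential commutes with
$$F=\omega+\sum_i(x_i+x'_{w^{-1}(i)})\,\partial_{y_i}.\tag{3}$$
Each crossing comes from a strict object with $\omega=0$, since $x_i-x_i'$ annihilates $m$ and $\Delta$. Formulas (1)–(3) are from [GHM].

We add one more strict object, with $w=1$:
$$E=R[v_1,\dots,v_n]\otimes\Lambda[\eta_1,\dots,\eta_n],\quad d=\sum v_i\partial_{\eta_i},\quad\xi_i=\partial_{\eta_i},\quad\omega=-2\sum x_i\partial_{v_i}.$$
Here $\deg v_i=t$ and $\deg\eta_i=(t/q)^{1/2}$. The differential of $E^y$ is $\sum(v_i+y_i)\partial_{\eta_i}$. So the inclusion $\mathbb 1\to E^y$ is a homotopy equivalence. It commutes with $\xi_i$ and $\omega$.

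Let $\mathcal S$ be the following dg category. Its objects are words in the $\sigma_i^{\pm1}$ and $E$ containing at least one $E$. Its morphisms, between words with the same permutation, are the bimodule maps that supercommute with all $\xi_i$. These have integral $h$-degree.

Concatenation makes $\mathcal S$ a non-unital monoidal dg category. Put $F(f)=[\omega,f]$. By (1), $F$ commutes with the differential. It is a derivation for composition and, by (2), for tensor product.

**Lemma 3.1.** The inclusion $\operatorname{Hom}_{\mathcal S}(M,N)\to\operatorname{Hom}(M^y,N^y)$ is a quasi-isomorphism.

*Proof.* Delete one letter $E$ from $N$ to obtain $N'$. Let $(H',d')$ be the complex of all bimodule maps $M\to N'$. The operators $\xi_i'=[\xi_i,-]$ on $H'$ anticommute with one another and with $d'$.

Since $N'$ is bounded below, $\operatorname{Hom}(M^y,N^y)$ is the space of graded power series $H'[[v,y]]\otimes\Lambda[\eta]$. After relabelling $v$ and $\eta$, its differential is
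$$d'+\sum v_i\partial_{\eta_i}+\sum y_i(\xi_i'+\partial_{\eta_i}).$$
The strict morphisms are the $y$-independent elements killed by every $\xi_i'+\partial_{\eta_i}$.

Conjugation by $\prod(1+\eta_i\xi_i')$ takes $\xi'_i+\partial_{\eta_i}$ to $\partial_{\eta_i}$. It takes the strict subcomplex to $H'[[v]]$, and the differential to
$$\Big(d'-\sum v_i\xi_i'\Big)+\sum(v_i+y_i)\partial_{\eta_i}.$$
In the coordinates $v$ and $v+y$, the second summand is a Koszul differential. It contracts the complex onto $H'[[v]]$. ∎

**Lemma 3.2.** Every $H^*\operatorname{Hom}_{\mathcal S}(M,N)$ is Lefschetz. So is $HY(M^y)$ when $M$ has trivial permutation.

*Proof.* Suppose $M$ has trivial permutation and underlying braid $\beta$. The inclusions $R\to E$ give an $F$-equivariant equivalence $\beta\to M^y$, so $HY(M^y)$ is Lefschetz by (F2). By Lemma 3.1, the map $f\mapsto f(1)$ is a quasi-isomorphism from $\operatorname{Hom}_{\mathcal S}(E,M)$ to the Hochschild degree zero part of $CY(M^y)$. It is $F$-equivariant. This proves the first claim when the source is $E$.

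In general, choose $M'\in\mathcal S$ such that $MM'$ represents the trivial braid, and a degree zero equivalence $\varphi:E\to MM'$. We have quasi-isomorphisms
$$\operatorname{Hom}_{\mathcal S}(M,N)\xrightarrow{-\otimes M'}\operatorname{Hom}_{\mathcal S}(MM',NM')\xrightarrow{-\circ\varphi}\operatorname{Hom}_{\mathcal S}(E,NM').$$
The first commutes with $F$. The class of $F(\varphi)$ lies in the degree $q/t$ part of $H^*\operatorname{Hom}(E,MM')\cong\mathbb C[x,y]$, which is zero. So the second commutes with $F$ on cohomology. ∎

### 3.2. Integrating $F$

The next lemma is an explicit form of derived induction from a Borel subgroup to $SL_2$.

**Lemma 3.3.** Consider complexes $V$ with integral $h$-grading and a closed operator $F$ of degree $q/t$, acting on tensor products by the Leibniz rule. There is a lax symmetric monoidal functor $V\mapsto V^\natural$ to graded complexes with an $SL_2$-action that preserves $\ell$ and has weight $h$. There is also a monoidal natural chain map $\mathrm{ev}:V^\natural\to V$.

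If $H^*V$ is Lefschetz, then $\mathrm{ev}$ is a quasi-isomorphism, and on cohomology it identifies the raising operator with $F$.

*Proof.* Let $O=\mathbb C[SL_2]$. Let $e$ be the raising operator for right translation; it is a derivation of $O$. Give $O$ its right weights, give $V$ the weight $h$, and let $\varepsilon$ be an odd variable of weight $-2$. Define
$$V^\natural=(O\otimes\Lambda[\varepsilon]\otimes V)_{\text{weight }0},\qquad d^\natural=d+\varepsilon(e+F).$$
The group acts by left translation on $O$.

Assign to $f\varepsilon^kv$ the $\ell$-degree $\ell(v)+k$, and let its $h$-degree be the left weight of $f$. Left and right weights agree modulo 2, so its parity is $c(v)+k$. Multiplication in $O\otimes\Lambda[\varepsilon]$ gives the lax symmetric monoidal structure.

Define $\mathrm{ev}$ by $f\mapsto f(1)$ and $\varepsilon\mapsto0$. It preserves degrees, since $f(1)\ne0$ forces the left and right weights of $f$ to be opposite.

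Suppose $H=H^*V$ is Lefschetz. Then $O\otimes H$ is a sum of finite-dimensional $\mathfrak{sl}_2$-modules. Hence $e+F$ maps weight $0$ onto weight $2$, and its kernel consists of the invariants. The long exact sequence gives
$$H^*(V^\natural)=(O\otimes H)^{SL_2}=\{g\mapsto g^{-1}v:v\in H\}.$$
Evaluation at $1$ identifies this with $H$, equivariantly. ∎

### 3.3. Proof of Theorem 3

Apply $\natural$ to all morphism complexes of $\mathcal S$. We obtain a non-unital monoidal dg category $\mathcal S^\natural$ on which $SL_2$ acts by monoidal automorphisms fixing every object. By Lemmas 3.2 and 3.3, $\mathrm{ev}:\mathcal S^\natural\to\mathcal S$ is a monoidal quasi-equivalence.

On $H^*\operatorname{End}(E)=\mathbb C[x,y]$ we have $F=2\sum x_i\partial_{y_i}$. So a suitable antidiagonal element $s\in SL_2$ acts by $x_i\mapsto y_i$, $y_i\mapsto-x_i$. It reverses $h$ and preserves $\ell$, which means that it exchanges $q$ and $t$.

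Braids are compact generators of $\mathcal D_n$. By Lemma 3.1 and derived Morita theory [K], there are equivalences
$$D(\mathcal S^\natural)\simeq D(\mathcal S)\simeq\mathcal D_n,$$
where $D$ denotes the derived category of graded dg modules. On semi-free twisted complexes they are given by applying $\mathrm{ev}$ and totalising, so they respect tensor products.

Let $\Phi$ be the autoequivalence induced by $s$. It respects tensor products, and hence the unit. Properties (1) and (2) hold by construction.

*Property (3) for trivial permutation.* On words with trivial permutation, $M\mapsto CY(M^y)$ is a dg $\mathcal S$-module whose action maps are $F$-equivariant. So $CY^\natural$ is an $SL_2$-equivariant $\mathcal S^\natural$-module. By Lemmas 3.2 and 3.3 it is quasi-isomorphic to $CY$.

Since $CY$ commutes with sums and twisted complexes, $CY(X)\simeq X\otimes^{\mathbf L}_{\mathcal S^\natural}CY^\natural$. The action of $s$ now gives $HY(\Phi X)\cong HY(X)^\dagger$.

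*Property (3) in general.* The closed degree zero maps $\sigma_1\to\sigma_1^{-1}$ are the multiples of the map $\psi$ that is the identity on $b_1$ and $y_1-y_2$ on $R$. Therefore $G=\operatorname{Cone}(\psi)$ satisfies $\Phi G\simeq G$. Cancelling the two copies of $b_1$ gives
$$G\simeq\Big(t^{-1/2}R[y]\otimes\Lambda[\eta],\ (y_1-y_2)\partial_\eta+(x_1-x_2)\eta\Big).$$

Let $X$ have permutation $w\neq1$. Choose a braid $\gamma$ such that the transposition of $\gamma\sigma_1\gamma^{-1}$ exchanges two points in one cycle of $w$. The permutation of $X\otimes\gamma G\gamma^{-1}$ has one more cycle than $w$. Identifying the $y$-variables of the two new cycles and setting $\eta=0$ gives a natural map
$$CY(X\otimes\gamma G\gamma^{-1})\to CY(X\otimes\gamma\gamma^{-1})\simeq CY(X).$$
By Lemma 2.1 this is a quasi-isomorphism for braids, hence for all $X$. Since $\Phi$ fixes $\gamma G\gamma^{-1}$, descending induction on the number of cycles proves (3). ∎

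**Lemma 3.4.** Place $FT_k$ on any $k$ consecutive strands.

(a) On $H^*\operatorname{Hom}(\mathbb 1,FT_k)=J_k$, the functor $\Phi$ acts by a nonzero scalar times $\alpha(x,y)\mapsto\alpha(y,-x)$.

(b) Conjugation by a braid that carries these strands in parallel to another position acts by a nonzero scalar times the relabelling of variables.

*Proof.* In each case, composing with the inverse substitution gives a module automorphism of a nonzero ideal of $\mathbb C[x,y]$. This is multiplication by a rational function. That function and its inverse are both integral over $\mathbb C[x,y]$, so it is a nonzero constant. ∎

## 4. Colours and their mirrors

### 4.1. Eigenmaps

For $\lambda\vdash k$, let $V_\lambda$ be the degree $\Sigma_\lambda$ part of $J_k$. Its elements are maps $\Sigma_\lambda\mathbb 1\to FT_k$. Call $\alpha_\lambda\in V_\lambda$ *admissible* if $\rho\operatorname{Cone}(\alpha_\lambda)$ annihilates, on both sides, every $P_S$ with $S^k=\lambda$. Admissible maps exist by (F1) and (F3).

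A very general element of $V_\lambda$, meaning one outside countably many proper subvarieties, is admissible. To see this, fix an equivalence $\rho FT_k\otimes P_S\simeq\Sigma_\lambda P_S$. Then $\rho\alpha_\lambda\otimes P_S$ is represented by an endomorphism of the minimal complex of $P_S$ that depends linearly on $\alpha_\lambda$. It is an equivalence exactly when it is invertible in each cohomological degree. These are countably many nonempty Zariski-open conditions. The same argument applies on the other side.

We may therefore choose a family $\alpha=(\alpha_\lambda)$ such that both $\alpha$ and
$$\alpha^\dagger_\lambda:=\alpha_{\lambda^t}(y,-x)$$
are admissible.

Admissible cones also annihilate the corresponding duals $P_S^\vee$ on both sides. This follows by dualising, because the dual of $\operatorname{Cone}(\alpha_\lambda)$ is a shift of $FT_k^{-1}\otimes\operatorname{Cone}(\alpha_\lambda)$, and $\rho FT_k$ acts on $P_S$ by a shift.

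### 4.2. The idempotents

We use the interpolation complexes of [EH1]. Let $\lambda\ne\nu$ be partitions of $k$ containing a common partition of $k-1$. Then $\Sigma_\nu/\Sigma_\lambda=q^it^{-j}$, where $i$ and $j$ have the same sign and $0<|i|,|j|<k$. Write $\nu<\lambda$ if they are positive, and $\nu>\lambda$ otherwise. Transposition reverses this relation.

Let $z$ have degree $\Sigma_\nu/\Sigma_\lambda$. For a graded $\mathbb C[z]$-module $W$, put
$$Z(W)=\Sigma_\lambda^{-1}\operatorname{Cone}\big(\alpha_\nu-z\alpha_\lambda:\ \Sigma_\nu W\otimes\mathbb 1\to W\otimes FT_k\big).$$
Define
$$U_{\lambda\nu}=Z(\mathbb C[z]),\qquad C_{\lambda\nu}=Z(\mathbb C[z^{\pm1}]/\mathbb C[z])[-1].$$
There is a *unit* $\mathbb 1\to U_{\lambda\nu}$, given by $\alpha_\lambda$ into $z^0\otimes FT_k$. There is a *counit* $C_{\lambda\nu}\to\mathbb 1$, given by projection onto $z^{-1}\otimes\mathbb 1$. Set
$$(Z^-_{\lambda\nu},Z^+_{\lambda\nu})=\begin{cases}(U_{\lambda\nu},C_{\lambda\nu})&\nu<\lambda,\\(C_{\lambda\nu},U_{\lambda\nu})&\nu>\lambda.\end{cases}$$
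Then $\rho Z^-$ is bounded above and $\rho Z^+$ is bounded below. Each has finitely many summands in every cohomological degree.

For a tableau $T$ with $r$ boxes, define
$$\mathbf P_T^\pm=\bigotimes_{(k,\nu)}Z^\pm_{T^k,\nu},\qquad\mathbf K_T=\bigotimes_{(k,\nu)}\operatorname{Cone}(\alpha_\nu).$$
The products run over $2\le k\le r$ and $\nu\vdash k$ with $T^{k-1}\subset\nu\ne T^k$. Fix any order of the factors, using corresponding orders for $T$ and $T^t$.

**Lemma 4.1.** Let $Y$ be a complex of Soergel bimodules, bounded above for the sign $-$ and bounded below for the sign $+$.

(a) If $\rho\operatorname{Cone}(\alpha_\nu)\otimes Y\simeq0$, then $\rho Z^\pm_{\lambda\nu}\otimes Y\simeq0$.

(b) If $\rho\operatorname{Cone}(\alpha_\lambda)\otimes Y\simeq0$, then the unit or counit gives $\rho Z^\pm_{\lambda\nu}\otimes Y\simeq Y$.

The same holds with $Y$ on the left.

*Proof.* The complex $Z^\pm_{\lambda\nu}$ is a half-infinite zigzag whose arrows alternate between $\alpha_\nu$ and $-\alpha_\lambda$. Pairing terms along $\alpha_\nu$ presents it as a one-sided twisted complex of shifts of $\operatorname{Cone}(\alpha_\nu)$. Pairing along $\alpha_\lambda$ presents the cone of the unit, or the kernel of the counit, as a one-sided twisted complex of shifts of $\operatorname{Cone}(\alpha_\lambda)$.

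After applying $\rho$ and tensoring with $Y$, the relevant pieces are contractible. Only finitely many meet each cohomological degree. If $\kappa$ is the sum of their contractions and $\delta$ is the twisting differential, then $\sum_j\kappa(-\delta\kappa)^j$ is finite in each degree and contracts the total complex. ∎

Put $\phi^-(q^it^j)=ri+j$ and $\phi^+(q^it^j)=i+rj$. Call a $y$-complex *$\pm$-convergent* if, below any bound on $\phi^\pm$, only finitely many of its bimodule summands have generators. The complexes $Z^\pm$ are $\pm$-convergent. The property is preserved by cones and tensor products.

**Lemma 4.2.** If $X\in\mathcal D_n$ is convergent and $\rho X\simeq0$, then $X\simeq0$.

*Proof.* Let $\beta$ be a braid. Since $\phi^\pm(t)>0$, the $y$-adic filtration of $\operatorname{Hom}(\beta,X)$ is finite in each degree. Its associated graded complex $\operatorname{Hom}(\rho\beta,\rho X)[y]$ is acyclic. Braids generate $\mathcal D_n$, so $X\simeq0$. ∎

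**Proposition 4.3.**

(a) We have $\rho\mathbf P_T^-\simeq P_T$ and $\rho\mathbf P_T^+\simeq P_T^\vee$. Also $P_T\otimes\rho\mathbf K_T\simeq\rho\mathbf K_T\simeq\rho\mathbf K_T\otimes P_T$.

(b) The objects $\mathbf P^\pm_T$ are idempotent and independent of the admissible family.

(c) $FT_r$ acts on $\mathbf P_T^\pm$ and on $\mathbf K_T$ by the shift $\Sigma_{T^r}$.

(d) We have $\Phi\mathbf P_T^\pm\simeq\mathbf P_{T^t}^\mp$ and $\Phi\mathbf K_T(\alpha)\simeq\mathbf K_{T^t}(\alpha^\dagger)$. This holds on any $r$ consecutive strands in $\mathcal D_n$.

*Proof.* (a) Let $S\ne T$, and let $k$ be the first index with $S^k\ne T^k$. Then $Z^-_{T^k,S^k}$ is a factor of $\mathbf P_T^-$. By Lemma 4.1(a), its reduction annihilates $P_S$.

The factors to its right are built by sums and cones from products of full twists, and each such product acts on $P_S$ by a shift. Hence $\rho\mathbf P_T^-\otimes P_S\simeq0$.

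Lemma 4.1(b) gives $\rho\mathbf P_T^-\otimes P_T\simeq P_T$. The decomposition of the unit in (F3) now gives $\rho\mathbf P_T^-\simeq P_T$. The same proof, with the dual decomposition, applies to $\mathbf P_T^+$. It also shows that $\rho\mathbf K_T$ annihilates every $P_S$ with $S\ne T$ on both sides, which gives the last claim.

(b) Let $\alpha,\alpha'$ be admissible. By (a) and Lemmas 4.1(b) and 4.2, each factor of $\mathbf P_T^\pm(\alpha)$ acts as the identity on $\mathbf P_T^\pm(\alpha')$, on either side. The same holds with the families exchanged. Hence
$$\mathbf P_T^\pm(\alpha)\simeq\mathbf P_T^\pm(\alpha)\otimes\mathbf P_T^\pm(\alpha')\simeq\mathbf P_T^\pm(\alpha').$$

(c) By (a) and Lemma 4.2, $\operatorname{Cone}(\alpha_{T^r})$ annihilates these objects.

(d) The functor $\Phi$ preserves sums and cones. By Lemma 3.4(a), it takes $U_{\lambda\nu}(\alpha)$ to $U_{\lambda^t\nu^t}(\alpha^\dagger)$, and likewise for $C_{\lambda\nu}$ and $\operatorname{Cone}(\alpha_\nu)$. Transposition reverses the order, so it exchanges $Z^+$ and $Z^-$. Now use monoidality of $\Phi$ and (b). ∎

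## 5. Proof of Theorem 2

Part (a) is contained in Proposition 4.3.

Present $L$ as a braid closure. Replace each component by the required number of blackboard-parallel strands, and insert a colour $X_i$ at one marked point of the $i$th component. Write $HY(L;X_1,\dots,X_p)$ for $HY$ of the resulting object. Put
$$\mathrm{Kos}(x)=\bigotimes_{j=1}^r\operatorname{Cone}(x_j),\qquad\mathrm{Kos}(y)=\bigotimes_{j=1}^r\operatorname{Cone}(y_j).$$
Define $\overline H$ using the colours $\mathbf K_T\otimes\mathrm{Kos}(x)\otimes\mathrm{Kos}(y)$.

*Invariance.* By Lemma 3.4(b), every factor of these colours slides through cabled crossings. Together with (F1), this gives independence of the marked points and invariance under braid relations and conjugation.

A Markov stabilisation changes the framing of one component by $\pm1$. On the cable, after Markov moves away from the marked points, this inserts $FT_r^{\pm1}$. By Proposition 4.3(c), the effect is an overall shift.

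*Part (b).* The functor $\Phi$ fixes the cabled braid and transposes the colours by Proposition 4.3(d). Theorem 3(3) gives the isomorphism. If all signs agree, the whole complex is convergent, taking for $r$ the largest tableau size. It is then finite-dimensional in each degree.

*Part (c).* Each component of the cable passes exactly once through a marked bundle. So by Lemma 2.1, $\overline H$ is, up to shift, the ordinary triply graded homology of the cable with $\rho\mathbf K_T\otimes\mathrm{Kos}(x)$ inserted.

It is finitely generated over $\mathbb C[x,y]$. The $x$-variables along one component of the cable act identically, with homotopies $\partial D/\partial y_i$. The variables at the marked points act by zero. Hence $\overline H$ is finite-dimensional.

In the Hecke algebra, where $t=q^{-1}$,
$$[\rho\mathbf K_T]=\prod_{(k,\nu)}(\Sigma_{T^k}-\Sigma_\nu)\cdot p_T,$$
and every factor is nonzero. This gives the statement about Euler characteristics.

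The dimension of each graded piece is upper semicontinuous in $\alpha$. There are only countably many diagrams, tableaux and degrees, so all these dimensions are constant for very general $\alpha$. We take this as the definition of $\overline H$, choosing $\alpha$ so that both $\alpha$ and $\alpha^\dagger$ are very general.

Finally, $\Phi$ exchanges $\mathrm{Kos}(x)$ and $\mathrm{Kos}(y)$. The symmetry follows from Proposition 4.3(d) and Theorem 3(3). ∎

## 6. Proof of Theorem 1

In this section we ignore overall shifts. We work on $r$ strands, with $B=R\otimes_{R^{S_r}}R$.

**Lemma 6.1.** Let $T$ be the one-row tableau and $\mathbf Q=\mathbf K_T\otimes\operatorname{Cone}(x_1)$. Then $\rho\mathbf Q\simeq Q_r$, and $H^*\operatorname{Hom}(\mathbb 1,\mathbf Q)\cong\mathbb C[x,y]/(x)$.

*Proof.* The factors of $\mathbf K_T$ are the cones of $\alpha_{(k-1,1)}$ for $2\le k\le r$. On $P_r$, this map induces an endomorphism of degree $qt^{1-k}$. By (F4), it equals $c_ku_k$ for a scalar $c_k$. Proposition 4.3(a) gives
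$$\rho\mathbf K_T\simeq\bigotimes_{k=2}^r\operatorname{Cone}(c_ku_k).$$
So $H^*\operatorname{Hom}(R,\rho\mathbf K_T)$ is a nonzero sum of shifts of $\mathbb C[u]/(u_k:c_k\ne0)$.

This space is bounded in cohomological degree, because $\mathbf K_T$ is bounded. Each $u_k$ with $k\ge2$ has nonzero cohomological degree, so every $c_k$ is nonzero. Therefore $\rho\mathbf Q\simeq Q_r$, and $H^*\operatorname{Hom}(R,\rho\mathbf Q)$ is one-dimensional.

The $y$-adic spectral sequence degenerates by parity, giving $H^*\operatorname{Hom}(\mathbb 1,\mathbf Q)\cong\mathbb C[y]$. The $x_i$ act by zero for degree reasons. ∎

The next lemma recognises a $y$-ified Koszul complex of the kind studied in [AH, C1].

**Lemma 6.2.** Let $X$ be a bounded $y$-complex with trivial permutation and finitely many summands. Suppose the minimal complex of $\rho X$ consists of shifts of $B$, and $H^*\operatorname{Hom}(\mathbb 1,X)\cong\mathbb C[x,y]/(y)$. Then
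$$X\simeq\Big(B[y]\otimes\Lambda[\eta_1,\dots,\eta_r],\ \sum_i\big(y_i\partial_{\eta_i}+(x_i-x_i')\eta_i\big)\Big).\tag{4}$$

*Proof.* By Gaussian elimination we may assume $X=(V\otimes B[y],D)$, where $V$ is a finite-dimensional graded space. Since $\operatorname{End}(B)=B$, we may also assume that all entries of $D$ lie in the ideal $(x,x',y)$.

We have $\operatorname{Hom}(R,B)\cong R$, with $x'$ acting as $x$. Therefore
$$\operatorname{Hom}(\mathbb 1,X)=(V[x,y],D|_{x'=x}).$$
The $x_i$ form a regular sequence on its cohomology. So $(V[y],D|_{x=x'=0})$ has one-dimensional cohomology.

Tensoring this last complex with the Koszul complex of the $y_i$ gives a spectral sequence from $\Lambda[\eta_1,\dots,\eta_r]$ to $V$. Each $\eta_i$ has $\ell=0$, while differentials have $\ell=1$. So the sequence degenerates. Thus $\dim V=2^r$, and $V$ lies in a single $\ell$-degree.

It follows that $D$ is linear in $x,x',y$. Write $D=d+\sum y_i\xi_i$ with $\xi_i\in\operatorname{End}(V)$. The equation for $D^2$ says that the $\xi_i$ generate an exterior algebra action and that $[d,\xi_i]=x_i-x_i'$.

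The common kernel of the $\xi_i$ injects into the cohomology of $(V[y],\sum y_i\xi_i)$, which is one-dimensional. So $V$ has simple socle over the self-injective algebra $\Lambda[\xi]$, and hence embeds in $\Lambda[\xi]$. By dimension, $V$ is free of rank one.

A homogeneous generator $v_0$ lies in the top cohomological degree, so $dv_0=0$. The relations $[d,\xi_i]=x_i-x_i'$ now determine $d$. Identifying $v_0$ with $\eta_1\cdots\eta_r$ and $\xi_i$ with $\partial_{\eta_i}$ gives (4). ∎

**Conclusion of the proof.** By Proposition 4.3(d),
$$\Phi\mathbf Q\simeq\mathbf K_{T^t}(\alpha^\dagger)\otimes\operatorname{Cone}(y_1)$$
on any $r$ consecutive strands. By Proposition 4.3(a), tensoring its reduction with the one-column idempotent leaves it unchanged. Sums of shifts of $B$ form a tensor ideal, so by (F3) its minimal complex consists of shifts of $B$.

By Lemma 6.1 and Theorem 3(2), $H^*\operatorname{Hom}(\mathbb 1,\Phi\mathbf Q)\cong\mathbb C[x,y]/(y)$. Lemma 6.2 therefore identifies $\Phi\mathbf Q$ with (4).

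Insert these colours on every component. Theorem 3 gives
$$HY\big(L;\mathbf Q\otimes\mathrm{Kos}(y)\big)^\dagger\cong HY\big(L;\Phi\mathbf Q\otimes\mathrm{Kos}(x)\big).$$
By Lemmas 2.1 and 6.1, the left side is $H_S(L)^\dagger$. By Lemma 2.1 and (4), the right side is the ordinary homology of the cable with $B\otimes\mathrm{Kos}(x)$ inserted.

Now split the 2-categorical idempotent $B=\mathrm{Ind}\circ\mathrm{Res}$ through the singular object $R^{S_r}$, as in [R]. Using (F5), slide $\mathrm{Ind}$ once around its component, away from $\mathrm{Res}$. This replaces the cable of that component by a single $r$-labelled strand. At the marked point it leaves
$$\mathrm{Res}\circ\mathrm{Kos}(x)\circ\mathrm{Ind}.$$
This is $\mathrm{Kos}(x)$ regarded as a complex of $R^{S_r}$-modules, with equal left and right actions. It is a graded free resolution of $\mathbb C$ over $R^{S_r}$, so it is homotopy equivalent to the Koszul complex of $e_1,\dots,e_r$.

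Doing this on every component gives the complex defining $H_\Lambda(L)$. ∎
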